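\documentclass[a4paper,12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist{nosep}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\kkk}{\mathtt{k}}
\newcommand{\aaa}{\mathtt{a}}
\newcommand{\bbb}{\mathtt{b}}
\newcommand{\vvv}{\mathtt{v}}
\newcommand{\www}{\mathtt{w}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\eps}{\varepsilon}
\newcommand{\roo}{\varrho}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
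\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}
\title{Diophantine Approximation for Furstenberg Measures on Projective Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  Almost no point of a non-degenerate self-similar measure is badly approximable. We prove the same for the Furstenberg measure of every finitely supported Zariski dense random walk on $SL_{d+1}(\R)$ with $d \ge 2$, although it is false for $d=1$. By decomposing the measure into cylinders and projections, we show that its expanding translates equidistribute in the space of lattices and that almost every point has an equidistributed orbit for each choice of weights.
\end{abstract}

\section{Introduction}

Let $G = SL_{d+1}(\R)$ and let $(A_1,\ldots,A_N) \in G^N$ be a tuple of matrices. We call the tuple \emph{Zariski dense} if the semigroup it generates is Zariski dense in $G$. Given such a tuple and a probability vector $(p_1,\ldots,p_N)$ with positive entries, there is exactly one Borel probability measure $\nu$ on $\RP^d$ for which
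\begin{equation*}
  \nu = \sum_{i=1}^N p_i (A_i)_*\nu.
\end{equation*}
This is the \emph{Furstenberg measure}. It gives no mass to hyperplanes, so by identifying $x$ with $[x:1]$ we may regard it as a measure on $\R^d$. It is the projective counterpart of a self-affine measure. We are interested in how well $\nu$-typical points are approximated by rational vectors.

A \emph{weight} is a vector $\br = (r_1,\ldots,r_d)$ of positive numbers with sum one. A point $x \in \R^d$ is \emph{$\br$-badly approximable} if
\begin{equation*}
  \inf\Bigl\{ q \max_i |qx_i-k_i|^{1/r_i} : q \in \N \text{ and } k \in \Z^d \Bigr\} > 0.
\end{equation*}
It is \emph{$\br$-Dirichlet improvable} if there is $\eps<1$ such that, for all large $Q$, the inequalities $1 \le q \le \eps Q$ and $|qx_i-k_i| \le \eps Q^{-r_i}$, $i \in \{1,\ldots,d\}$, have an integer solution. Both properties can be read from the space $Y = G/\Gamma$ of unimodular lattices, where $\Gamma = SL_{d+1}(\Z)$. Let $m_Y$ be the Haar probability measure on $Y$ and, for $x,\bt \in \R^d$, write
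\begin{equation*}
  u(x) = \begin{pmatrix} I & x \\ 0 & 1 \end{pmatrix}
  \quad\text{and}\quad
  a_\bt = \diag(e^{t_1},\ldots,e^{t_d},e^{-t_1-\cdots-t_d}).
\end{equation*}
We say that $x$ is \emph{$\br$-generic} for $z \in Y$ if
\begin{equation*}
  \lim_{T \to \infty} \frac{1}{T} \int_0^T f(a_{t\br}u(x)z) \dd t = \int_Y f \dd m_Y
\end{equation*}
for all $f \in C_c(Y)$. Let $z = \Z^{d+1}$. The orbit of an $\br$-badly approximable point is bounded, and the orbit of an $\br$-Dirichlet improvable point eventually avoids a neighborhood of $z$; see \cite{Dani,KleinbockWeiss}. An $\br$-generic point therefore has neither property.

Kleinbock, Lindenstrauss, and Weiss \cite{KLW} asked how much of the metric theory of Lebesgue measure survives for natural fractal measures. Einsiedler, Fishman, and Shapira \cite{EFS} showed that almost no point of the middle-third Cantor set is badly approximable, and Simmons and Weiss extended this to self-similar sets.

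\begin{theorem}[Simmons-Weiss \cite{SimmonsWeiss}] \label{thm:SW}
  Suppose that $X \subset \R^d$ is the attractor of finitely many contracting similarities which satisfy the open set condition and preserve no finite union of proper affine subspaces. Then almost every point of $X$, with respect to the Hausdorff measure in its dimension, is $(\frac1d,\ldots,\frac1d)$-generic for $\Z^{d+1}$.
\end{theorem}

There has been much progress since. Prohaska, Sert, and Shi \cite{PSS} treated affine systems whose linear parts are matched with the weight, and Khalil, Luethi, and Weiss \cite{KhalilLuethiWeiss} treated all weights for rational self-similar carpets. Following work of Khalil and Luethi \cite{KhalilLuethi}, B\'enard, He, and Zhang \cite{BHZ1,BHZ2} proved effective equidistribution and Khintchine's theorem for self-similar measures. Effective results are now also available for products of self-similar measures \cite{AggarwalGorodnik,Zhang}, and Khintchine's theorem for images of self-similar measures is studied in \cite{Shao}.

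The usual route to such results is to compare the diagonal flow with a random walk on $Y$. For Furstenberg measures with $d \ge 2$ this comparison is not available: the random walk follows its own Lyapunov exponents and a random flag, and drifts away from $a_{t\br}$ at linear speed. If the matrices have integer entries, the walk started from $\Z^{d+1}$ does not move at all. For $d=1$ this is a real obstruction. Indeed, the four matrices
\begin{equation*}
  \begin{pmatrix} 0 & 1 \\ 1 & a \end{pmatrix}\begin{pmatrix} 0 & 1 \\ 1 & b \end{pmatrix}, \qquad a,b \in \{1,2\},
\end{equation*}
form a Zariski dense tuple whose Furstenberg measures live on numbers with bounded partial quotients, and all such numbers are badly approximable.

Our goal is to decide whether Theorem \ref{thm:SW} holds for Furstenberg measures when $d \ge 2$. To our knowledge, this was known only for special walks whose Furstenberg measure is very regular, such as the absolutely continuous examples in \cite{BQregularity}. We show that there is no obstruction. Our first main result concerns translates of the measure.

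\begin{theorem} \label{thm:main1}
  Suppose that $d \ge 2$ and that $\nu$ is a Furstenberg measure of a Zariski dense tuple in $SL_{d+1}(\R)$. Then
  \begin{equation*}
    \int_{\R^d} f(a_\bt u(x)z) \dd\nu(x) \to \int_Y f \dd m_Y
  \end{equation*}
  as $\min_i t_i \to \infty$, for all $z \in Y$ and $f \in C_c(Y)$.
\end{theorem}

No assumption is made on separation, domination, or the dimension of $\nu$, and the matrices may have integer entries. The second main result concerns individual points.

\begin{theorem} \label{thm:main2}
  Suppose that $d \ge 2$ and that $\nu$ is a Furstenberg measure of a Zariski dense tuple in $SL_{d+1}(\R)$. If $\br$ is a weight and $z \in Y$, then $\nu$-almost every point is $\br$-generic for $z$. In particular, $\nu$-almost no point is $\br$-badly approximable or $\br$-Dirichlet improvable.
\end{theorem}

Our method gives no rate of convergence, and we do not prove a Khintchine theorem for $\nu$.

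The starting point of the proofs comes from the work of Batsis, K\"aenm\"aki, and Kempton on local dimensions of self-affine measures; see \cite[Lemma 5.1 and Theorem 5.2]{BKK}, which build on Falconer and Kempton \cite{FalconerKempton}. They describe the measure at a small scale by a cylinder, stopped when a singular value reaches that scale, and by a projection of the whole measure in a Furstenberg direction determined by the preceding letters. We use the same description for $\nu$. It turns a long cylinder into a projection of $\nu$ placed on a unipotent orbit in $Y$. When $d \ge 2$, these projections have non-trivial fibers, and different pasts produce different fibers. Two cylinders which meet in $Y$ are therefore forced apart, and they separate in a unipotent direction. This produces the invariance needed for Ratner's theorem \cite{Ratner}.

The comparison of nearby orbits is a form of Ratner's shearing argument. Combining it with a change of the recent past and martingale convergence goes back to Benoist and Quint \cite{BQdrift} and to Eskin and Mirzakhani \cite{EskinMirzakhani}. We also adapt the non-divergence argument of Kleinbock and Margulis \cite{KleinbockMargulis} and use it in place of the linearization technique of Dani and Margulis \cite{DaniMargulis}.

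The theorems apply, for example, to the hitting measure of the simple random walk on $SL_{d+1}(\Z)$. The following proposition gives two further examples. Recall that the \emph{Jacobi-Perron map} sends $(x_1,x_2) \in (0,1)^2$ to $(x_2/x_1-a,1/x_1-b)$, where $(a,b) = (\lfloor x_2/x_1 \rfloor,\lfloor 1/x_1 \rfloor)$ is the \emph{digit}. We write $E_{ij}$ for the matrix units.

\begin{prop} \label{thm:examples}
  The conclusions of Theorems \ref{thm:main1} and \ref{thm:main2} hold for the following measures:
  \begin{enumerate}[(1)]
    \item The Furstenberg measures of the matrices $I+\sum_{j \ne i}E_{ij}$, $i \in \{1,2,3\}$, which generate the Rauzy gasket \cite{ArnouxStarosta}.
    \item The distribution of the point whose Jacobi-Perron digits are independent and identically distributed, when the support of the digit distribution is a finite subset of $\{(a,b) \in \Z^2 : 0 \le a < b\}$ not contained in a line.
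  \end{enumerate}
\end{prop}

Thus, in contrast with ordinary continued fractions, a typical vector with bounded Jacobi-Perron digits is not badly approximable.

The paper is organized as follows. Section \ref{sec:random-matrices} collects facts on random matrix products and describes $\nu$ on cylinders. Section \ref{sec:non-degeneracy} shows that the resulting measures on $Y$ avoid the cusp and the algebraic obstructions. Section \ref{sec:invariance} contains the shearing argument, and the results stated above are proved in Section \ref{sec:equidistribution}.

\section{Products of Random Matrices} \label{sec:random-matrices}

From now on $d \ge 2$, and a Zariski dense tuple and a positive probability vector are fixed. The letters $C$ and $c$ denote large and small positive constants which may change at each occurrence. They may depend on the fixed data and on the degree of the polynomials or the representation in question. They are uniform in the projection $\Psi$ and, until Section \ref{sec:equidistribution}, in the element $g \in G$ introduced below. All norms on vectors, covectors, and their exterior powers are Euclidean. For a homogeneous polynomial $P$ on $\R^{d+1}$, possibly vector-valued, $\|P\|$ is the maximum of $|P|$ on the unit sphere.

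\subsection{Shift Space}

Write $\Sigma = \{1,\ldots,N\}^\N$, and let $\Sigma_n$ and $\Sigma_*$ be the sets of words of length $n$ and of finite length. We denote the first $n$ letters of $\iii \in \Sigma$ by $\iii|_n$, the cylinder of $\jjj \in \Sigma_*$ by $[\jjj]$, and the left shift by $\sigma$. For $\jjj = j_1 \cdots j_n$ we set $A_\jjj = A_{j_1} \cdots A_{j_n}$. Let $\mu$ be the Bernoulli measure on $\Sigma$ given by $(p_1,\ldots,p_N)$, and let $\E$ be the expectation with respect to $\mu$.

A \emph{stopping time} is an almost everywhere defined function $n \colon \Sigma \to \N \cup \{0\}$ such that each set $\{n=j\}$ is a union of cylinders of length $j$. We use repeatedly that $\sigma^n\iii$ then has distribution $\mu$ and is independent of $\iii|_n$.

\subsection{Furstenberg Measure}

The following lemma collects the classical results that we need.

\begin{lemma} \label{thm:classical}
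  The Lyapunov exponents satisfy $\lambda_1 > \cdots > \lambda_{d+1}$, and the following properties hold:
  \begin{enumerate}[(1)]
    \item For $\mu$-almost every $\iii$ there is a unit vector $\xi(\iii)$ such that all limit points of $A_{\iii|_n}/\|A_{\iii|_n}\|$ have range $\R\xi(\iii)$. This line has distribution $\nu$.
    \item If $P \ne 0$ is a homogeneous polynomial of degree $D$ and $\eps>0$, then $\mu(\{\iii : |P(\xi(\iii))| \le \eps\|P\|\}) \le C\eps^c$.
    \item Let $\eps>0$, $j \in \{1,2,3\}$, and let $\omega$ be a unit covector on $\wedge^j\R^{d+1}$. Outside a set of measure $Ce^{-cn}$, where $C$ and $c$ depend on $\eps$ but not on $\omega$, both $\frac1n\log|\omega A_{\iii|_n}|$ and $\frac1n\log\|{\wedge^j}A_{\iii|_n}\|$ are within $\eps$ of $\lambda_1+\cdots+\lambda_j$.
    \item Let $j \in \{1,2\}$, and let $v$ be a unit vector and $\omega$ a unit covector on $\wedge^j\R^{d+1}$. Outside a set of measure $Ce^{-cn}$, we have $|\omega(A_{\iii|_n}v)| \ge e^{-n}|A_{\iii|_n}v|$.
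  \end{enumerate}
\end{lemma}

\begin{proof}
  A Zariski dense tuple is strongly irreducible and proximal in all exterior and symmetric powers, and its Lyapunov exponents are distinct; see \cite{GoldsheidMargulis}. Property (1) is Furstenberg's theorem; see \cite[Chapter III]{BougerolLacroix}. Property (2) is Guivarc'h's regularity theorem \cite[Theorem 14.1]{BQbook} applied in the $D$th symmetric power, where the Furstenberg measure is the image of $\nu$ under the Veronese map. Properties (3) and (4) are the large deviation estimates for norms and matrix coefficients; see \cite[Chapters 13 and 14]{BQbook}.
\end{proof}

By (1), the vector $\xi(\jjj\iii)$ is parallel to $A_\jjj\xi(\iii)$ for all $\jjj \in \Sigma_*$ and $\mu$-almost all $\iii$.

\subsection{Cylinders and Projections}

By a \emph{projection} we mean a map
\begin{equation*}
  \Psi(\xi) = \frac{L\xi}{\phi(\xi)},
\end{equation*}
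where $\phi$ is a unit covector on $\R^{d+1}$ and $L \colon \R^{d+1} \to \R^d$ is a linear map, of any rank, whose restriction $B$ to $\ker\phi$ is non-zero. Let $\phi^\sharp$ be the unit vector with $\phi(\phi^\sharp)=1$ and put $b = L\phi^\sharp$. Then
\begin{equation} \label{eq:affine-form}
  \Psi(\xi) = b + B\zeta, \qquad \text{where } \zeta = \frac{\xi}{\phi(\xi)} - \phi^\sharp \in \ker\phi.
\end{equation}
If $\xi = \xi(\iii)$, then $|\zeta| \le |\phi(\xi)|^{-1}$, so Lemma \ref{thm:classical}(2) gives
\begin{equation} \label{eq:tail}
  \mu(\{\iii : |\zeta| \ge R\}) \le CR^{-c}.
\end{equation}
We call $\|B\|$ the \emph{size} of $\Psi$. The singular values of $B$ are $\alpha_1(B) \ge \alpha_2(B) \ge \cdots$, and $\theta(B) \in \R^d$ is a unit vector along a longest axis of the image of the unit ball.

For $\jjj \in \Sigma_*$, the map $\Psi_\jjj = \Psi \circ A_\jjj$ is again a projection, with
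\begin{equation*}
  \phi_\jjj = \frac{\phi A_\jjj}{|\phi A_\jjj|}, \qquad B_\jjj = BM_\jjj, \qquad M_\jjj = \frac{A_\jjj|_{\ker\phi_\jjj}}{|\phi A_\jjj|} \colon \ker\phi_\jjj \to \ker\phi.
\end{equation*}
Since $\|M_i^{\pm1}\| \le C$, one letter changes the size by a bounded factor. The basic identity
\begin{equation} \label{eq:factorization}
  \Psi(\xi(\jjj\iii)) = \Psi_\jjj(\xi(\iii))
\end{equation}
says that the conditional distribution of $\Psi \circ \xi$ on $[\jjj]$ is the projection of $\nu$ by $\Psi_\jjj$. This is the analogue of the factorization in \cite[Lemma 5.1]{BKK}. The next lemma shows that these projections typically become small and nearly one-dimensional.

\begin{lemma} \label{thm:thin}
  Let $\Psi$ be a projection and $m \in \N$. Outside a set of measure $Ce^{-cm}$, the maps $B_n = B_{\iii|_n}$ satisfy the following for all $n \ge m$:
  \begin{enumerate}[(1)]
    \item $\|{\wedge^2}A_{\iii|_n}\| \le e^{-cn}|\phi A_{\iii|_n}|^2$ and $\|B_n\| \le e^{-cn}\|B\|$.
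    \item $\alpha_2(B_n) \le e^{-cn}\alpha_1(B_n)$.
    \item The lines spanned by $\theta(B_n)$ and $\theta(B_m)$ make an angle at most $Ce^{-cm}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The restriction of a $j$-form $\omega$ to $\ker\phi$ has norm $|\omega \wedge \phi|$. Hence
  \begin{equation} \label{eq:forms}
    |\omega \circ M_\jjj| = \frac{|(\omega \wedge \phi)A_\jjj|}{|\phi A_\jjj|^{j+1}} \quad\text{and}\quad \|{\wedge^j}M_\jjj\| \le \frac{\|{\wedge^{j+1}}A_\jjj\|}{|\phi A_\jjj|^{j+1}}.
  \end{equation}
  Fix $\eps>0$ much smaller than $\lambda_1-\lambda_2$ and $\lambda_2-\lambda_3$, and let $\eta$ be the covector $\xi \mapsto \langle \theta(B),L\xi \rangle$, so that $|\eta \wedge \phi| = \|B\|$. Apply Lemma \ref{thm:classical}(3), for all $n \ge m$, to $\phi$, to $\eta \wedge \phi$, and to the norms of the exterior powers. Together with \eqref{eq:forms}, this gives (1) and
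  \begin{align*}
    \alpha_1(B_n) &\ge \|B\|e^{n(\lambda_2-\lambda_1-3\eps)}, \\
    \alpha_1(B_n)\alpha_2(B_n) &\le \|B\|^2e^{n(\lambda_2+\lambda_3-2\lambda_1+4\eps)}.
  \end{align*}
  Thus $\alpha_2(B_n)/\alpha_1(B_n) \le e^{n(\lambda_3-\lambda_2+10\eps)}$, which proves (2). The component of $B_{n+1}$ orthogonal to $\theta(B_n)$ has norm at most $C\alpha_2(B_n)$, while $\alpha_1(B_{n+1}) \ge c\alpha_1(B_n)$. Consecutive lines therefore make an angle at most $Ce^{-cn}$, and (3) follows by summing.
\end{proof}

In particular, for each $\ell \ge 0$,
\begin{equation*}
  n_\ell(\iii) = \min\{n \ge 0 : \|B_{\iii|_n}\| \le e^\ell\}
\end{equation*}
is a stopping time. If $\|B\| > e^\ell$, then $\|B_{\iii|_n}\| \ge ce^\ell$ for all $n \le n_\ell(\iii)$.

For a vector-valued polynomial $F$ on $\R^d$, define
\begin{equation*}
  \|F\|_\Psi = \max\{|F(b+B\zeta)| : \zeta \in \ker\phi \text{ and } |\zeta| \le 1\}.
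\end{equation*}

\begin{lemma} \label{thm:good}
  For polynomials $F$ of degree at most $D$, the following hold:
  \begin{enumerate}[(1)]
    \item $c\|F\|_\Psi \le \|F\|_{\Psi_i} \le C\|F\|_\Psi$ for all $i \in \{1,\ldots,N\}$.
    \item If $0<\eps<1$, then $\eps\|F\|_\Psi \le |F(\Psi(\xi(\iii)))| \le \eps^{-1}\|F\|_\Psi$ outside a set of measure $C\eps^c$.
    \item For $\mu$-almost every $\iii$, we have $\limsup_{n \to \infty}\|F\|_{\Psi_{\iii|_n}} \le C|F(\Psi(\xi(\iii)))|$ for all $F$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The function $P(\xi) = \phi(\xi)^DF(\Psi(\xi))$ is the homogenization of the polynomial $\zeta \mapsto F(b+B\zeta)$. By the equivalence of norms, $\|P\|$ is comparable to $\|F\|_\Psi$. Replacing $\Psi$ by $\Psi_\jjj$ replaces $P$ by $|\phi A_\jjj|^{-D}P \circ A_\jjj$, which gives (1). Claim (2) follows from Lemma \ref{thm:classical}(2) applied to $P$ and to $\phi$. Finally, if $\phi(\xi(\iii)) \ne 0$, then Lemma \ref{thm:classical}(1) implies
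  \begin{equation*}
    \frac{\|P \circ A_{\iii|_n}\|}{|\phi A_{\iii|_n}|^D} \to \frac{|P(\xi(\iii))|}{|\phi(\xi(\iii))|^D} = |F(\Psi(\xi(\iii)))|,
  \end{equation*}
  which proves (3).
\end{proof}

\section{Non-Degeneracy} \label{sec:non-degeneracy}

We begin with a version of the non-divergence theorem of Kleinbock and Margulis \cite{KleinbockMargulis}. The proof follows theirs, with stopping times in place of balls. We identify a primitive subgroup $\Delta \subset \Z^q$ with the exterior product of one of its bases.

\begin{prop} \label{thm:KM}
  Let $h \colon \R^d \to SL_q(\R)$ be a polynomial map of degree at most $D$, and suppose that $\|h\Delta\|_\Psi \ge 1$ for all non-zero primitive subgroups $\Delta \subset \Z^q$. Then the set of $\iii$ for which $h(\Psi(\xi(\iii)))\Z^q$ contains a non-zero vector of length at most $\eps$ has measure at most $C\eps^c$.
\end{prop}

\begin{proof}
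  Write $\|\Delta\|_n = \|h\Delta\|_{\Psi_{\iii|_n}}$ and $\|\Delta\|_\infty = |h(\Psi(\xi(\iii)))\Delta|$. By Lemma \ref{thm:good}(1), there is $0<\gamma<1$ such that $\|\Delta\|_{n+1} \ge \gamma\|\Delta\|_n$. Given a chain $\FF$ of primitive subgroups, call a non-zero primitive subgroup \emph{free} if it does not belong to $\FF$ but is comparable under inclusion with all members of $\FF$.

  Start from the empty chain at time $m_0=0$. Suppose that at time $m_j$ we have a chain with $j$ members, all of whose free subgroups satisfy $\|\Delta\|_{m_j} \ge \gamma^j$. Let $m_{j+1}$ be the first later time at which some free subgroup has $\|\Delta\|_{m_{j+1}} < \gamma^j$. If there is no such time, we stop. Otherwise we add one such subgroup to the chain, making a choice that depends only on $\iii|_{m_{j+1}}$. All subgroups which were free satisfy $\|\Delta\|_{m_{j+1}} \ge \gamma^{j+1}$, so the construction can be continued. It ends with a chain $\FF$ having at most $q$ members.

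  Let $0<\delta<1$. Each member of $\FF$ had norm in $[\gamma^q,1]$ when it was added. By \eqref{eq:factorization} and Lemma \ref{thm:good}(2), applied conditionally on each word $\iii|_{m_j}$, outside a set of measure $C\delta^c$ we have
  \begin{equation*}
    \gamma^q\delta \le \|\Delta\|_\infty \le \delta^{-1}
  \end{equation*}
  for all $\Delta \in \FF$. By Lemma \ref{thm:good}(3), the subgroups which remain free satisfy $\|\Delta\|_\infty \ge c$.

  Let $v \in \Z^q \setminus \{0\}$, and let $\Delta^-$ be the largest member of $\FF \cup \{\{0\}\}$ not containing $v$. The smallest primitive subgroup $\Delta$ containing $\Delta^-$ and $v$ is either free or in $\FF$. With the convention $\|\{0\}\|_\infty=1$, we get
  \begin{equation*}
    c\delta \le \|\Delta\|_\infty \le \|\Delta^-\|_\infty|h(\Psi(\xi(\iii)))v| \le \delta^{-1}|h(\Psi(\xi(\iii)))v|.
  \end{equation*}
  The claim follows by choosing $\delta = C\eps^{1/2}$.
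\end{proof}

Let $\RR$ be the countable family of non-trivial irreducible finite-dimensional representations of $G$. Each $V \in \RR$ is defined over $\Q$. We fix a $\Gamma$-invariant lattice $V_\Z$ of rational vectors and identify $(V,V_\Z)$ with $(\R^q,\Z^q)$. Given a projection $\Psi$ and $g \in G$, define
\begin{equation*}
  y(\iii) = u(\Psi(\xi(\iii)))g\Gamma,
\end{equation*}
and let $\beta(\Psi,g)$ be the distribution of $y$. By \eqref{eq:factorization}, the conditional distribution of $y$ on $[\jjj]$ is $\beta(\Psi_\jjj,g)$. We set
\begin{equation*}
  \roo_V(\Psi,g) = \inf_{v \in V_\Z \setminus \{0\}} \|u(\,\cdot\,)gv\|_\Psi
  \quad\text{and}\quad
  \roo_V^*(\Psi,g) = \inf_\Delta \|u(\,\cdot\,)g\Delta\|_\Psi,
\end{equation*}
where $\Delta$ ranges over the non-zero proper primitive subgroups of $V_\Z$. As $V$ is irreducible, no such $\Delta$ is fixed by $G$. Decomposing the exterior powers of $V$ over $\Q$, we thus find a finite set $\RR_V \subset \RR$ such that
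\begin{equation} \label{eq:rho-star}
  \roo_V^*(\Psi,g) \ge c\min_{V' \in \RR_V}\roo_{V'}(\Psi,g).
\end{equation}
A sequence $(\Psi_k,g_k)$ is \emph{non-degenerate} if $\roo_V(\Psi_k,g_k) \to \infty$ for all $V \in \RR$. The sizes of $\Psi_k$ then tend to infinity, since by Minkowski's theorem each lattice $u(b_k)g_k\Z^{d+1}$ contains a non-zero vector of bounded length.

\begin{lemma} \label{thm:avoid}
  Let $V \in \RR$ have dimension $q$, let $\chi$ be a unit covector on $V$, and let $R \ge 1$. If $\roo_V^*(\Psi,g) \ge R^{2q}$, then the set of $\iii$ for which $u(\Psi(\xi(\iii)))gV_\Z$ contains a vector $v$ with
  \begin{equation*}
    0<|v|<R \quad\text{and}\quad |\chi(v)|<R^{-2q}
  \end{equation*}
  has measure at most $CR^{-c}$.
\end{lemma}

\begin{proof}
  Let $S \in SL(V)$ multiply $\ker\chi$ by $R^{-2}$ and its orthogonal complement by $R^{2(q-1)}$. The exterior powers of $S$ shrink lengths by a factor of at most $R^{2q}$, so $h(x) = Su(x)g$, acting on $V$, satisfies the assumption of Proposition \ref{thm:KM}. A vector $v$ as in the statement has $|Sv| \le 2/R$.
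\end{proof}

We next show that non-degeneracy passes to most long cylinders, provided that their direction is known in advance.

\begin{lemma} \label{thm:inherit}
  For each $V \in \RR$ there is $K \ge 1$ with the following property. Let $\theta \in \R^d$ be a unit vector, $n$ a stopping time, and $R \ge 1$. If $\roo_V^*(\Psi,g) \ge R^K$, then the set of $\iii$ for which
  \begin{equation*}
    \|B_{\iii|_n}\| \ge R^K, \quad \sphericalangle(\R\theta(B_{\iii|_n}),\R\theta) \le R^{-K}, \quad\text{and}\quad \roo_V(\Psi_{\iii|_n},g) < R
  \end{equation*}
  has measure at most $CR^{-c}$.
\end{lemma}

\begin{proof}
  We may assume that $R$ is large. Let $q=\dim V$, let $D$ be the degree of $u$ acting on $V$, and put $K = (2q+1)(D+2)$. Denote by $Z_\theta$ the generator of $s \mapsto u(s\theta)$ in $V$. It is linear in $\theta$, and $\|Z_\theta\| \ge c$ because the Lie algebra of $G$ is simple.

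  Let $\iii$ belong to the set in question and write $\jjj = \iii|_n$. There is $v \in V_\Z \setminus \{0\}$ such that the polynomial $F(\zeta) = u(b_\jjj+B_\jjj\zeta)gv$ is bounded by $R$ on the unit ball. Hence $F$ and its gradient are bounded by $CR^{D+1}$ on the ball of radius $R$. By \eqref{eq:factorization} and \eqref{eq:tail}, outside a set of measure $CR^{-c}$ the vector $v_* = u(\Psi(\xi(\iii)))gv$ equals $F(\zeta)$ for some $\zeta$ with $|\zeta| \le R$. One of the directional derivatives of $F$ at $\zeta$ is $\|B_\jjj\|Z_{\theta(B_\jjj)}v_*$. It follows that
  \begin{equation*}
    |v_*| \le CR^{D+1} \quad\text{and}\quad |Z_\theta v_*| \le CR^{D+1-K}.
  \end{equation*}
  Choose a unit covector $\chi$, depending only on $\theta$, such that $|\chi(w)| \le C|Z_\theta w|$ for all $w \in V$. The claim follows from Lemma \ref{thm:avoid} with $R^{D+2}$ in place of $R$.
\end{proof}

The final lemma of this section is the only place where Ratner's theorem is used. Convergence of measures on $Y$ always refers to test functions in $C_0(Y)$.

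\begin{lemma} \label{thm:rigidity}
  If $(\Psi_k,g_k)$ is non-degenerate, then the measures $\beta(\Psi_k,g_k)$ are tight. If they converge to a measure $\beta$ which is invariant under a unipotent element $h \ne I$, then $\beta = m_Y$.
\end{lemma}

\begin{proof}
  By \eqref{eq:rho-star}, Lemma \ref{thm:avoid} applies for any fixed $V$, $\chi$, and $R$ once $k$ is large. Taking $V=\R^{d+1}$, we obtain tightness from Mahler's criterion. The existence of a vector as in Lemma \ref{thm:avoid} is an open condition on $Y$. Letting first $k \to \infty$ and then $R \to \infty$, we get
  \begin{equation} \label{eq:diffuse}
    \beta(\{g\Gamma : gV_\Z \cap \ker\chi \ne \{0\}\}) = 0
  \end{equation}
  for all $V \in \RR$ and all non-zero covectors $\chi$.

  Write $h = \exp Z$ with $Z$ nilpotent, and let $W = \exp(\R Z)$. Let $Y_W$ be the set of points $g\Gamma$ such that, for some $V \in \RR$, the lattice $gV_\Z$ contains a non-zero $W$-fixed vector. This set is $W$-invariant. The $W$-fixed vectors form a proper subspace of each $V \in \RR$, so $\beta(Y_W)=0$ by \eqref{eq:diffuse}.

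  By Ratner's theorem \cite{Ratner} and \cite[Proposition 3.2]{Shah1991}, every $W$-ergodic probability measure other than $m_Y$ is carried by points $g\Gamma$ for which $\Ad(g^{-1})Z$ lies in a proper Lie subalgebra $\mathfrak{h} \subset \mathfrak{sl}_{d+1}(\R)$ defined over $\Q$. The exterior product of a rational basis of $\mathfrak{h}$ is fixed by $g^{-1}Wg$. It is not fixed by $G$, since $\mathfrak{h}$ is not an ideal. Passing to an irreducible component, we see that $g\Gamma \in Y_W$.

  The $W$-invariant probability measure $\int_0^1 \exp(sZ)_*\beta \dd s$ gives no mass to $Y_W$, and hence it equals $m_Y$. Each $\exp(sZ)_*\beta$ is $h$-invariant, and $m_Y$ is $h$-ergodic by Moore's theorem \cite{Moore}. Thus $\exp(sZ)_*\beta = m_Y$ for almost all $s$, and so $\beta = m_Y$.
\end{proof}

\section{Unipotent Invariance} \label{sec:invariance}

In this section, we prove equidistribution for non-degenerate sequences of nearly one-dimensional projections. Write $E = E_{1,d+1}$ and $u_s = u(se_1) = I+sE$. A projection with values in $\R e_1$ is given by a scalar function $\psi = \eta/\phi$, where $\eta$ and $\phi$ are covectors and $|\phi|=1$. Its size is $|\eta \wedge \phi|$.

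Given two such functions $\psi = \eta/\phi$ and $\psi' = \eta'/\phi'$ and an element $h \in G$, we define the \emph{displacement}
\begin{equation*}
  H(\xi) = u_{\psi'(\xi)}hu_{-\psi(\xi)}.
\end{equation*}
With $\kappa = h_{d+1,1}$, we have $EhE = \kappa E$. Therefore
\begin{equation} \label{eq:P}
  P = \phi\phi'(H-I) = \phi\phi'(h-I) + \eta'\phi Eh - \eta\phi'hE - \kappa\eta\eta'E
\end{equation}
is a matrix-valued quadratic form. The following lemma shows that a bounded displacement between long cylinders is nearly unipotent.

\begin{lemma} \label{thm:unipotent}
  Let $\ell$ be large. Suppose that $\|h-I\| \le e^{-\ell}$, $|\phi-\phi'| \le e^{-\ell}$, $\|P\| \le C$, and
  \begin{equation*}
    |\eta \wedge \phi| \ge \max\{ce^\ell,e^{-\ell/2}|\eta|\}, \qquad |\eta' \wedge \phi'| \ge \max\{ce^\ell,e^{-\ell/2}|\eta'|\}.
  \end{equation*}
  Then the entries of $P$ on and below the diagonal have norm $O(e^{-\ell/2})$.
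\end{lemma}

\begin{proof}
  The upper right entry of $P$ is
  \begin{equation*}
    Q = h_{1,d+1}\phi\phi' + h_{d+1,d+1}\eta'\phi - h_{1,1}\eta\phi' - \kappa\eta\eta'.
  \end{equation*}
  On $\ker\phi$ it factors as $Q = -\eta(h_{1,1}\phi'+\kappa\eta')$. The norm of a product of two linear forms is comparable to the product of their norms. On $\ker\phi$, the form $\eta$ has norm at least $ce^\ell$ and $\phi'$ has norm at most $e^{-\ell}$. Hence $|\kappa||\eta' \wedge \phi| \le Ce^{-\ell}$. Since
  \begin{equation*}
    |\eta' \wedge \phi| \ge |\eta' \wedge \phi'| - e^{-\ell}|\eta'| \ge \tfrac12e^{-\ell/2}|\eta'|,
  \end{equation*}
  we get $|\kappa||\eta'| \le Ce^{-\ell/2}$. On $\ker\phi'$ we have $Q = \eta'(h_{d+1,d+1}\phi-\kappa\eta)$, and the same argument gives $|\kappa||\eta| \le Ce^{-\ell/2}$.

  The last three terms of \eqref{eq:P} are supported in the first row and the last column. On and below the diagonal they contribute only $\kappa\eta'\phi$ to the first diagonal entry and $-\kappa\eta\phi'$ to the last. This proves the claim.
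\end{proof}

\begin{theorem} \label{thm:local}
  If $(\Psi_k,g_k)$ is non-degenerate and $\alpha_2(B_k) \to 0$, then $\beta(\Psi_k,g_k) \to m_Y$.
\end{theorem}

\begin{proof}
  We first reduce to scalar functions. Replace $B_k$ in \eqref{eq:affine-form} by its component along $\theta(B_k)$. By \eqref{eq:tail}, this multiplies $y$ by an element which tends to $I$ in measure, and it changes each $\roo_V$ by a bounded factor. After absorbing $u(b_k)$ into $g_k$ and multiplying on the left by an element of the compact group $\diag(SO(d),1)$, we may assume that $\Psi_k = \psi_ke_1$.

  Fix a dense sequence $(f_j)_{j \ge 1}$ in the unit ball of $C_0(Y)$, and identify a measure $\beta$ of mass at most one with the square summable sequence $(2^{-j-1}\beta(f_j))_j$. The Hilbert norm $\|\cdot\|_*$ then metrizes convergence, and all distances are at most one. If the claim fails, we may pass to a subsequence and find $\eps>0$ such that
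  \begin{equation} \label{eq:far}
    \|\beta(\Psi_k,g_k)-m_Y\|_* \ge 2\eps
  \end{equation}
  for all $k$. By Lemma \ref{thm:rigidity}, there is a compact set $Y_0 \subset Y$ to which all these measures give mass at least $1-\eps/8$. Constants may now depend on $Y_0$.

  \medskip\noindent\emph{Step 1: Typical sequences.}
  For a given $k$, write $\beta_\jjj = \beta((\Psi_k)_\jjj,g_k)$. Then $\beta_{\iii|_n}$ is a bounded martingale, so
  \begin{equation*}
    e_k(\ell) = \E\|\beta_{\iii|_{n_\ell}}\|_*^2
  \end{equation*}
  is non-increasing in $\ell$. Passing to a further subsequence, we may assume that $e_k(\ell) \to e(\ell)$ for all $\ell \in \frac12\N$. The limit $e$ is bounded and monotone, and hence $\delta_\ell = e(\ell/2)-e(\ell^3)+1/\ell \to 0$ as $\ell \to \infty$.

  For each large integer $\ell$ we fix an index $k=k(\ell)$, as large as needed below, and drop it from the notation. In particular, we assume that $\psi$ has size larger than $e^{\ell^3}$ and that
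  \begin{equation*}
    X_\ell(\iii) = \|\beta_{\iii|_{n_{\ell/2}}} - \beta_{\iii|_{n_{\ell^3}}}\|_*
  \end{equation*}
  satisfies $\E X_\ell^2 = e_k(\ell/2)-e_k(\ell^3) \le \delta_\ell$. Decompose
  \begin{equation*}
    \iii = \aaa\bbb\kkk, \qquad \aaa = \iii|_{n_{\ell^3}}, \quad \bbb \in \Sigma_{\ell^2}, \quad \kkk \in \Sigma.
  \end{equation*}
  The three parts are independent. We call $\iii$ \emph{typical} if the following hold:
  \begin{enumerate}[(a)]
    \item $\E(X_\ell \mid [\iii|_n]) \le \delta_\ell^{1/4}$ for all $n$.
    \item $y(\iii) \in Y_0$.
    \item $n_\ell(\iii) \le |\aaa|+\ell^4$, and $|\phi_{\iii|_n}(\xi(\sigma^n\iii))| \ge e^{-\ell/2}$ for $|\aaa| \le n \le |\aaa|+\ell^4$.
    \item $\|{\wedge^2}A_{\kkk|_j}\| \le e^{-cj}|\phi_{\aaa\bbb}A_{\kkk|_j}|^2$ for all $j \ge \ell^2$.
  \end{enumerate}
  By Doob's maximal inequality, (a) fails with probability at most $\delta_\ell^{1/4}$. By Lemmata \ref{thm:thin}(1) and \ref{thm:classical}(2), the probabilities that (c) or (d) fail tend to zero. For large $\ell$, atypical sequences thus have measure at most $\eps/4$.

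  Apply Lemma \ref{thm:inherit} with $\theta=e_1$, $n=n_{\ell^3}$, and $R=\ell$. If finite sets $\RR_\ell$ increase to $\RR$ slowly enough and $k(\ell)$ is large enough, then, with probability tending to one,
  \begin{equation} \label{eq:a-nondeg}
    \roo_V(\Psi_\aaa,g) \ge \ell \quad\text{for all } V \in \RR_\ell.
  \end{equation}
  Since $\beta(\Psi,g) = \E\beta_\aaa$, it follows from \eqref{eq:far} that
  \begin{equation} \label{eq:a-far}
    \|\beta_\aaa-m_Y\|_* \ge \eps
  \end{equation}
  with probability at least $\eps$. By Markov's inequality, we can therefore fix $\aaa$ and $\kkk$ such that \eqref{eq:a-nondeg} and \eqref{eq:a-far} hold, and the words $\bbb \in \Sigma_{\ell^2}$ for which $\aaa\bbb\kkk$ is typical have total measure at least $\frac12$.

  \medskip\noindent\emph{Step 2: Two nearby cylinders with different fibers.}
  Let $\aaa\bbb\kkk$ be typical and put $J = n_\ell(\aaa\bbb\kkk)-|\aaa\bbb|$. As one letter changes the size by a bounded factor, $\ell^2 < J \le \ell^4$. For $0 \le j \le J$, write
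  \begin{equation*}
    \psi^j = \psi_{\aaa\bbb(\kkk|_j)} - \psi(\xi(\aaa\bbb\kkk)) = \frac{\eta_j}{\phi_j}, \qquad \phi_j = \phi_{\aaa\bbb(\kkk|_j)}.
  \end{equation*}
  By \eqref{eq:factorization}, $\eta_j$ vanishes at $\xi(\sigma^j\kkk)$, and so $|\eta_j \wedge \phi_j| \ge |\eta_j||\phi_j(\xi(\sigma^j\kkk))|$. Together with (c), this gives
  \begin{equation} \label{eq:long}
    |\eta_j \wedge \phi_j| \ge \max\{ce^\ell,e^{-\ell/2}|\eta_j|\}.
  \end{equation}
  In particular, $|\eta_J| \le e^{3\ell/2}$.

  Classify the words $\bbb$ according to the value of $J$, the pair $(\eta_J,\phi_J)$ up to precision $e^{-4\ell}$, and the point $y(\aaa\bbb\kkk) \in Y_0$ up to precision $e^{-4\ell}$. At most $e^{C\ell}$ classes are needed, so one of them has measure at least $e^{-C\ell}$. Fix a word $\bbb$ in this class.

  Since $d \ge 2$, there is a unit vector $v \in \ker\eta_0 \cap \ker\phi_0$. The vectors $\xi_\pm = (\phi_0^\sharp \pm v)/\sqrt2$ are orthonormal, and
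  \begin{equation} \label{eq:same-fiber}
    \psi^0(\xi_+) = \psi^0(\xi_-), \qquad \phi_0(\xi_\pm) = 1/\sqrt2.
  \end{equation}
  Write $\psi_\aaa = \eta_\aaa/\phi_\aaa$, so that $|\eta_\aaa \wedge \phi_\aaa| \ge ce^{\ell^3}$. For $\bbb' \in \Sigma_{\ell^2}$ we have
  \begin{equation*}
    \psi_{\aaa\bbb'}(\xi_+)-\psi_{\aaa\bbb'}(\xi_-) = \frac{(\eta_\aaa \wedge \phi_\aaa)(A_{\bbb'}\xi_+ \wedge A_{\bbb'}\xi_-)}{\phi_\aaa(A_{\bbb'}\xi_+)\phi_\aaa(A_{\bbb'}\xi_-)}.
  \end{equation*}
  The matrices $A_{\bbb'}^{\pm1}$ have norm at most $e^{C\ell^2}$. Applying Lemma \ref{thm:classical}(4) to the three matrix coefficients above, we see that
  \begin{equation} \label{eq:different-fiber}
    |\psi_{\aaa\bbb'}(\xi_+)-\psi_{\aaa\bbb'}(\xi_-)| \ge e^{\ell^3-C\ell^2} \quad\text{and}\quad |\phi_{\aaa\bbb'}(\xi_\pm)| \ge e^{-C\ell^2}
  \end{equation}
  outside a set of words $\bbb'$ of measure $Ce^{-c\ell^2}$. For large $\ell$ this is less than $e^{-C\ell}$, so we can fix $\bbb'$ in the class of $\bbb$ satisfying \eqref{eq:different-fiber}. Objects attached to $\bbb'$ are marked with a prime. By the choice of the classes, $J'=J$ and
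  \begin{equation*}
    y(\aaa\bbb'\kkk) = hy(\aaa\bbb\kkk)
  \end{equation*}
  for some $h \in G$ with $\|h-I\| \le Ce^{-4\ell}$.

  \medskip\noindent\emph{Step 3: A displacement of unit size.}
  Let $H_j$ be the displacement defined by $\psi^j$, $(\psi')^j$, and $h$, and let $P_j$ be the corresponding quadratic form \eqref{eq:P}. If $i$ is letter number $j+1$ of $\kkk$, then
  \begin{equation*}
    P_{j+1} = \frac{P_j \circ A_i}{|\phi_jA_i||\phi_j'A_i|},
  \end{equation*}
  so $\|P_{j+1}\|/\|P_j\|$ is bounded above and below.

  For $j=J$, the pairs $(\eta_J,\phi_J)$ and $(\eta_J',\phi_J')$ differ by at most $Ce^{-4\ell}$, and $|\eta_J|,|\eta_J'| \le e^{3\ell/2}$. Hence \eqref{eq:P} gives $\|P_J\| \le Ce^{-\ell} < 1$.

  For $j=0$, the element $h$ cancels by \eqref{eq:same-fiber}, and we get
  \begin{equation*}
    H_0(\xi_+)H_0(\xi_-)^{-1} = u_s, \qquad s = \psi_{\aaa\bbb'}(\xi_+)-\psi_{\aaa\bbb'}(\xi_-).
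  \end{equation*}
  By \eqref{eq:same-fiber} and \eqref{eq:different-fiber}, $\|H_0(\xi_\pm)\| \le 1+e^{C\ell^2}\|P_0\|$. Since $\|H^{-1}\| \le \|H\|^d$ for $H \in G$, it follows that
  \begin{equation*}
    e^{\ell^3-C\ell^2} \le |s| \le (1+e^{C\ell^2}\|P_0\|)^{d+1}.
  \end{equation*}
  Thus $\|P_0\| \ge e^{c\ell^3}$, and consequently $\|P_j\| \ge 1$ for all $j \le \ell^2$ when $\ell$ is large.

  We conclude that there is $j$ with $\ell^2 \le j < J$ and $1 \le \|P_j\| \le C$. For this $j$, condition (d) gives
  \begin{equation*}
    |\phi_j \wedge \phi_j'| \le \frac{\|{\wedge^2}A_{\kkk|_j}\|}{|\phi_{\aaa\bbb}A_{\kkk|_j}||\phi_{\aaa\bbb'}A_{\kkk|_j}|} \le e^{-c\ell^2}.
  \end{equation*}
  Changing the signs of both $\eta_j'$ and $\phi_j'$ does not affect $H_j$, so we may assume that $|\phi_j-\phi_j'| \le e^{-\ell}$. In view of \eqref{eq:long}, Lemma \ref{thm:unipotent} applies to $P_j$.

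  \medskip\noindent\emph{Step 4: Passing to the limit.}
  Put $\www_\ell = \aaa\bbb(\kkk|_j)$, $\www_\ell' = \aaa\bbb'(\kkk|_j)$, and $H^\ell = H_j$. By \eqref{eq:factorization},
  \begin{equation} \label{eq:coupling}
    y(\www_\ell'\jjj) = H^\ell(\xi(\jjj))y(\www_\ell\jjj)
  \end{equation}
  for $\mu$-almost all $\jjj \in \Sigma$. Let $\ell \to \infty$ along a subsequence on which $\beta_\aaa \to \beta$, $\phi_j \to \phi_\infty$, and $P_j \to P_\infty$. Then $P_\infty \ne 0$, and $P_\infty$ is strictly upper triangular by Lemma \ref{thm:unipotent}. By Lemma \ref{thm:classical}(2), for $\mu$-almost every $\jjj$,
  \begin{equation*}
    H^\ell(\xi(\jjj)) \to h_\jjj = I + \frac{P_\infty(\xi(\jjj))}{\phi_\infty(\xi(\jjj))^2},
  \end{equation*}
  and $h_\jjj$ is unipotent and different from $I$.

  Fix $\vvv \in \Sigma_*$. For large $\ell$, the projections attached to all prefixes of $\www_\ell\vvv$ have size larger than $e^{\ell/2}$. The martingale property and (a) then give
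  \begin{equation*}
    \|\beta_{\www_\ell\vvv}-\beta_\aaa\|_* \le \E(X_\ell \mid [\www_\ell\vvv]) \le \frac{\E(X_\ell \mid [\www_\ell])}{\mu([\vvv])} \le \frac{\delta_\ell^{1/4}}{\mu([\vvv])}.
  \end{equation*}
  Hence $\beta_{\www_\ell\vvv} \to \beta$, and likewise $\beta_{\www_\ell'\vvv} \to \beta$. It follows that
  \begin{equation} \label{eq:stable}
    \int_\Sigma f_\jjj(y(\www_\ell\jjj)) \dd\mu(\jjj) \to \int_\Sigma \beta(f_\jjj) \dd\mu(\jjj)
  \end{equation}
  for every bounded measurable map $\jjj \mapsto f_\jjj \in C_0(Y)$. Indeed, we have just shown this for maps that depend on finitely many letters, and these are dense in $L^1(\mu,C_0(Y))$.

  Let $f \in C_0(Y)$, and integrate $f$ of both sides of \eqref{eq:coupling} over $[\vvv]$. The left-hand side equals $\mu([\vvv])\beta_{\www_\ell'\vvv}(f)$. On the right-hand side we use the uniform continuity of $f$, dominated convergence, and \eqref{eq:stable}. In the limit,
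  \begin{equation*}
    \mu([\vvv])\beta(f) = \int_{[\vvv]} \beta(f \circ h_\jjj) \dd\mu(\jjj).
  \end{equation*}
  As $\vvv$ and $f$ are arbitrary, $\beta$ is invariant under $h_\jjj$ for $\mu$-almost all $\jjj$. By \eqref{eq:a-nondeg}, $\beta$ is the limit along a non-degenerate sequence, so Lemma \ref{thm:rigidity} gives $\beta = m_Y$. This contradicts \eqref{eq:a-far}.
\end{proof}

\section{Equidistribution} \label{sec:equidistribution}

In this section, we apply Theorem \ref{thm:local} to the cylinders of an expanding translate. Fix $z = g\Gamma \in Y$; constants may now depend on $g$. For $\bt \in (0,\infty)^d$, write $\underline{t} = \min_i t_i$ and let $\Lambda_\bt$ be the diagonal $d \times d$ matrix with entries $e^{t_i+t_1+\cdots+t_d}$. Then $a_\bt u(x) = u(\Lambda_\bt x)a_\bt$. The distribution of $a_\bt u(x)z$ under $\nu$ is therefore $\beta(\Psi^\bt,a_\bt g)$, where
\begin{equation*}
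  \Psi^\bt(\xi) = \frac{\Lambda_\bt(\xi_1,\ldots,\xi_d)}{\xi_{d+1}}.
\end{equation*}
We denote the corresponding linear parts by $B^\bt_\jjj$. The following expansion estimate is well known, see \cite{Shah1996,KleinbockWeiss}, and we include its short proof.

\begin{lemma} \label{thm:expansion}
  If $V \in \RR$, then $\roo_V(\Psi^\bt,a_\bt g) \ge ce^{\underline{t}}$.
\end{lemma}

\begin{proof}
  Let $\Pi$ be the spectral projection onto the top eigenspace of $a_{(1,\ldots,1)}$ in $V$. On the weight space of a weight $(w_1,\ldots,w_{d+1})$, the element $a_\bt$ acts by $\exp\sum_{i=1}^d t_i(w_i-w_{d+1})$. The set of weights is invariant under permutations of the coordinates. Hence, for weights in the range of $\Pi$, the integers $w_i-w_{d+1}$ are non-negative, and they are not all zero since $V$ is non-trivial. Thus $a_\bt$ expands the range of $\Pi$ by at least $ce^{\underline{t}}$.

  The kernel of $\Pi$ is invariant under the block lower triangular subgroup of $G$, and the product of this subgroup with $u(\R^d)$ is dense in $G$. If $\Pi u(x)v=0$ for all $x$, then $Gv \subset \ker\Pi$, and so $v=0$ by irreducibility. Therefore $v \mapsto \max_{|x| \le 1}|\Pi u(x)v|$ is a norm, and
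  \begin{equation*}
    \|u(\,\cdot\,)a_\bt gv\|_{\Psi^\bt} = \max_{|x| \le 1}|a_\bt u(x)gv| \ge ce^{\underline{t}}|gv| \ge ce^{\underline{t}}
  \end{equation*}
  for all $v \in V_\Z \setminus \{0\}$.
\end{proof}

Let $n(\bt)$ be the stopping time $n_\ell$ of $\Psi^\bt$ with $\ell = \sqrt{\underline{t}}$, and let
\begin{equation*}
  \beta^\bt_\iii = \beta(\Psi^\bt_{\iii|_{n(\bt)}},a_\bt g)
\end{equation*}
be the conditional distribution on the stopped cylinder containing $\iii$.

\begin{prop} \label{thm:cylinders}
  Let $(\bt_k)$ be a sequence such that $\underline{t}_k \ge ck$ for all $k$. Then $\beta^{\bt_k}_\iii \to m_Y$ for $\mu$-almost all $\iii$.
\end{prop}

\begin{proof}
  Fix $V \in \RR$ and let $\underline{t}$ be large. Write $\ell = \sqrt{\underline{t}}$, $m = \lceil \ell \rceil$, and $n=n(\bt)$. Since $\Psi^\bt$ has size at least $e^{\underline{t}}$, we have $n \ge c\ell^2 > m$. By Lemma \ref{thm:thin}, outside a set of measure $Ce^{-c\ell}$,
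  \begin{equation} \label{eq:thin-cylinder}
    \alpha_2(B^\bt_{\iii|_n}) \le e^{-\ell} \quad\text{and}\quad \sphericalangle(\R\theta(B^\bt_{\iii|_n}),\R\theta(B^\bt_{\iii|_m})) \le e^{-c_0\ell},
  \end{equation}
  where $0<c_0<\frac12$ is a constant.

  For each $\jjj \in \Sigma_m$, Lemma \ref{thm:expansion}, \eqref{eq:rho-star}, and Lemma \ref{thm:good}(1) give
  \begin{equation*}
    \roo_V^*(\Psi^\bt_\jjj,a_\bt g) \ge e^{\ell^2-C\ell} \ge e^\ell.
  \end{equation*}
  We may therefore apply Lemma \ref{thm:inherit} to $\Psi^\bt_\jjj$, with the stopping time $n-m$, the vector $\theta = \theta(B^\bt_\jjj)$, and $R = e^{c_0\ell/K}$. Averaging over $\jjj$ and using \eqref{eq:thin-cylinder}, we find that
  \begin{equation} \label{eq:nondeg-cylinder}
    \roo_V(\Psi^\bt_{\iii|_n},a_\bt g) \ge e^{c_0\ell/K}
  \end{equation}
  outside a set of measure $Ce^{-c\ell}$.

  These measures are summable along $(\bt_k)$. By the Borel-Cantelli lemma, for $\mu$-almost every $\iii$ and each $V \in \RR$, the estimates \eqref{eq:thin-cylinder} and \eqref{eq:nondeg-cylinder} hold for all large $k$. The stopped cylinders of $\iii$ thus satisfy the assumptions of Theorem \ref{thm:local}.
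\end{proof}

It remains to deduce the results announced in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main1}]
  Every sequence with $\underline{t}_k \to \infty$ has a subsequence to which Proposition \ref{thm:cylinders} applies. Since $\beta(\Psi^\bt,a_\bt g) = \E\beta^\bt_\iii$, the claim follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
  We use a law of large numbers for weakly correlated variables, in the spirit of Chaika and Eskin \cite{ChaikaEskin}. In superscripts and stopping times, we abbreviate $t\br$ to $t$. Let $y_t(\iii) = u(\Psi^t(\xi(\iii)))a_{t\br}z$, which is the point $a_{t\br}u(x)z$ for $[x:1] = \R\xi(\iii)$. It suffices to prove that, for each smooth compactly supported $f$,
  \begin{equation} \label{eq:discrete-birkhoff}
    \frac1T\sum_{t=1}^T f(y_t(\iii)) \to \int_Y f \dd m_Y
  \end{equation}
  for $\mu$-almost all $\iii$. Indeed, the continuous averages are obtained by applying this to $\int_0^1 f \circ a_{s\br} \dd s$, and $f$ may be taken from a countable dense set.

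  Put $X_t = f(y_t)-\beta^t_\iii(f)$. This variable is bounded and has conditional mean zero given $\iii|_{n(t)}$. By Proposition \ref{thm:cylinders}, \eqref{eq:discrete-birkhoff} follows once we show that the averages of $X_t$ tend to zero almost surely.

  Let $1 \le s \le t-2\sqrt{t}$ and $\jjj = \iii|_{n(t)}$. As $\|\Lambda_{s\br}\Lambda_{t\br}^{-1}\| \le e^{s-t}$, we have
  \begin{equation*}
    \|B^s_\jjj\| \le e^{s-t}\|B^t_\jjj\| \le e^{-\sqrt{t}}.
  \end{equation*}
  In particular $n(s) \le n(t)$, so $\beta^s_\iii$ is determined by $\jjj$. Moreover, by \eqref{eq:affine-form}, \eqref{eq:tail}, and \eqref{eq:factorization}, the variable $f(y_s)$ differs from a function of $\jjj$ by at most $Ce^{-c\sqrt{t}}$ in $L^1(\mu)$, where $C$ depends on $f$. Hence $|\E X_sX_t| \le Ce^{-c\sqrt{t}}$. Bounding the remaining correlations by a constant, we get
  \begin{equation*}
    \E\biggl(\frac1T\sum_{t=1}^T X_t\biggr)^2 \le CT^{-1/2}.
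  \end{equation*}
  This is summable along $T=j^4$, so the averages tend to zero almost surely along this sequence. Since $X_t$ is bounded and $(j+1)^4/j^4 \to 1$, they do so along all $T$. This proves that $\nu$-almost every point is $\br$-generic for $z$. The last claim of the theorem is the case $z=\Z^{d+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{thm:examples}]
  We verify Zariski density, using the fact that the Zariski closure of a subsemigroup of $G$ is a group.

  In case (1), the Lie algebra of the Zariski closure contains the rank one nilpotent matrices $Z_i = \sum_{j \ne i}E_{ij}$. These have no common kernel, the range of $Z_i$ is spanned by $e_i$, and $Z_je_i = e_j$ for $j \ne i$. Hence the Lie algebra acts irreducibly on $\mathbb{C}^3$. The only proper irreducible subalgebras of $\mathfrak{sl}_3(\mathbb{C})$ are the conjugates of $\mathfrak{so}_3(\mathbb{C})$, whose non-zero nilpotent elements have rank two. The tuple is therefore Zariski dense.

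  In case (2), the inverse branch of the Jacobi-Perron map with digit $(a,b)$ is the projective action of
  \begin{equation*}
    A(a,b) = \begin{pmatrix} 0 & 0 & 1 \\ 1 & 0 & a \\ 0 & 1 & b \end{pmatrix} = (I+aE_{21}+bE_{31})A(0,0).
  \end{equation*}
  The digits are not collinear, so the quotients $A(a,b)A(a',b')^{-1}$ generate a Zariski dense subgroup of $\{I+sE_{21}+tE_{31} : s,t \in \R\}$. The Zariski closure thus contains this group and the cyclic permutation matrix $A(0,0)$. By conjugation, it contains all elementary matrices, and hence it is $SL_3(\R)$.

  Since $0 \le a<b$, the branches map $[0,1]^2$ into itself. By uniqueness, the Furstenberg measure is supported on this square, and it gives no mass to the boundary. For $\mu$-almost every $\iii$, all the points $\R\xi(\sigma^n\iii)$ therefore lie in $(0,1)^2$, and the Jacobi-Perron digits of $\R\xi(\iii)$ are the ones listed by $\iii$. The distribution in (2) is thus a Furstenberg measure of a Zariski dense tuple.
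\end{proof}

\end{document}
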